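\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{prf}[1]
  {\par\medskip\noindent{\bf Proof of {#1}.}}{\hfill\qed\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pt}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The elliptic--hyperbolic Ishimori system]
{Generic global regularity and blow-up for the
elliptic--hyperbolic Ishimori system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integrable Ishimori system of elliptic--hyperbolic type is studied for
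smooth data of arbitrary size and arbitrary degree. The solution is global
for a dense $G_\delta$ set of data. This cannot be extended to all data: a
Schwartz datum is given whose solution becomes discontinuous in finite time.
A global solution either scatters or has Dirichlet energy tending to
infinity, and the second case occurs whenever the degree is not zero.
The proofs use a one dimensional Dirac system along the characteristics of
the mean flow, and an identity which makes the zeros of the associated
Fredholm determinant overdetermined.
\end{abstract}
\maketitle

\section{Ishimori system of elliptic--hyperbolic type}

This paper concerns the following initial value problem for a spin field
$S=S(t,x,y)$ with values in the unit sphere $\mathbb S^2\subset\R^3$:
\begin{equation}\label{Ish}
\left\{
\begin{aligned}
&S_t=S\times(S_{xx}+S_{yy})+\varphi_xS_x-\varphi_yS_y,\\
&\varphi=\int_{-\infty}^x\int_{-\infty}^y S\cdot(S_x\times S_y)\,dy'dx',\\
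&S(0)=S_0 .
\end{aligned}
\right.
\end{equation}
With $X=(x+y)/\sqrt2$, $Y=(y-x)/\sqrt2$ and $\phi=-\varphi$, it is the case
$\beta=1$ of
\begin{equation}\label{Ish2}
\begin{aligned}
&S_t=S\times(S_{XX}+S_{YY})+\beta(\phi_XS_Y+\phi_YS_X),\\
&\phi_{XX}-\phi_{YY}=-2S\cdot(S_X\times S_Y),
\end{aligned}
\end{equation}
with the usual radiation condition on the mean flow $\phi$.

Ishimori \cite{I} introduced his model as a two dimensional version of the
Heisenberg spin chain, and $\beta=1$ is the coupling for which it has a Lax
pair. It comes in two types. In the elliptic--hyperbolic type \eqref{Ish2}
the mean flow solves a wave equation. In the hyperbolic--elliptic type the
signatures of the two second order operators are exchanged.

The scaling $S(\lambda^2t,\lambda x,\lambda y)$ preserves \eqref{Ish} and
the Dirichlet energy $\|\nabla S\|_2^2$, but this energy is not a constant of
motion. What is conserved is the indefinite integral $\int S_x\cdot S_y$,
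together with the degree
\[
\deg S=\frac1{4\pi}\int_{\R^2}S\cdot(S_x\times S_y)\in\mathbb Z .
\]
Moreover the wave equation for $\phi$ causes a nonlocal loss of one derivative.

For the hyperbolic--elliptic type the Cauchy problem was studied by Soyeur
\cite{So}, Kenig--Nahmod \cite{KN} and Bejenaru--Ionescu--Kenig \cite{BIK},
among others. Less is known for \eqref{Ish2}. Hayashi--Saut \cite{HS} obtained
global solutions for small analytic data; see also \cite{HN}.
Kenig--Ponce--Vega \cite{KPV} proved local well-posedness for large data whose
stereographic projection lies in a weighted Sobolev space. Such maps have
degree zero. These results allow a general $\beta$. For $\beta=1$ an inverse
spectral formalism and families of exact solutions were developed in
\cite{KM,DK,Im}. To our knowledge it has remained open whether large smooth
solutions of \eqref{Ish} exist for all time, and how they behave if they do.

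We answer both questions. Put $e=(0,0,1)$, $H^\infty=\bigcap_kH^k(\R^2)$ and
\[
\cX=\{S:\R^2\to\mathbb S^2\ ;\ S-e\in H^\infty\}.
\]
This is a complete metric space with the topology of $H^\infty$, and it
contains maps of every degree. A \emph{solution} on an interval $I$ is a curve
in $\cX$ which satisfies \eqref{Ish} and for which $S-e\in C^1(I;H^k)$ for all
$k$. Reversing $t$ and the sign of $S_2$ maps solutions to solutions, so
each statement on positive times has a counterpart for negative times.

\begin{thm}[the local theory]\label{thm;local}
For every $S_0\in\cX$ there is a unique maximal solution, defined on an open
interval $(T_-,T_+)\ni0$. On each compact subinterval, the solutions with
data near $S_0$ exist and depend continuously on the data. If $T_+<\infty$,
then
\[
\|\nabla S(t)\|_2^2\ge 8\log\frac1{T_+-t}-C,\qquad 0\le t<T_+ .
\]
\end{thm}

\begin{thm}[the generic case]\label{thm;generic}
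The data for which $(T_-,T_+)=\R$ form a dense $G_\delta$ subset of $\cX$.
For each $T>0$, the data whose solution exists on $[-T,T]$ form an open
dense subset.
\end{thm}

The exceptional set is not empty.

\begin{thm}[the singular case]\label{thm;blow}
There is $S_0\in\cX$, with $S_0-e$ in the Schwartz class, such that $T_+=1$ and
$\|\nabla S(t)\|_\infty\ge c/(1-t)$ for $t$ near $1$. As $t\uparrow1$, $S(t)$
converges in $C^\infty_{\rm loc}(\R^2\setminus\{0\})$ to a map $S_*$ with
\[
\lim_{r\to0}S_*(r\cos\vartheta,r\sin\vartheta)
=(0,-\sin4\vartheta,\cos4\vartheta).
\]
\end{thm}

The last theorem describes all global solutions.

\begin{thm}[large time]\label{thm;long}
Suppose $T_+=\infty$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] As $t\to\infty$, $S(t)\to e$ uniformly, and there is
$\psi_+\in H^\infty$ such that for every $k$
\[
\|(S_1+iS_2)(t)-e^{it\Delta}\psi_+\|_{H^k}+\|S_3(t)-1\|_{H^k}\to0 .
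\]
\item[(b)] $\|\nabla S(t)\|_2\to\infty$ as $t\to\infty$.
\end{enumerate}
If $\deg S_0\ne0$, then {\rm(b)} holds. There is a global solution with
Schwartz data for which $\|\nabla S(t)\|_2^2\ge ct$ for all large $t$.
\end{thm}

\noindent{\bf Remark.}
The degree is locally constant on $\cX$. Hence the generic solution of any
nonzero degree is smooth for all time and has unbounded energy. It also follows
that $\cX$ contains no travelling or time periodic solution other than $e$.

\medskip
The proofs rest on a homeomorphism between $\cX$ and the set of scalar
functions $W\in H^\infty$ for which a Fredholm determinant $\tau_W(x,y)$ has no
zero. It conjugates \eqref{Ish} to $W_t=i\Delta W$. Several ingredients of this
transform are classical. We use Nizhnik's approach \cite{N} to the inverse
problem for the one dimensional Dirac system, by triangular factorization in
the sense of Gohberg--Krein \cite{GK2}. Our finite rank formulas are of the
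kind found in \cite{DK,Im}, and the unitary matrix \eqref{Zfin} is a
characteristic function in the sense of Liv\v sic \cite{Br}.

The main issue is whether $\tau_W$ can vanish along the free flow. The
Davey--Stewartson~I equation is related to the same Dirac system and is
globally solvable in the Schwartz class \cite{FS}. There the two potentials of
the Dirac system are conjugate up to sign. For \eqref{Ish} their moduli are
$|S_x|/2$ and $|S_y|/2$, so this symmetry is lost. The determinant is complex
and does vanish. A complex function of $(t,x,y)$ usually has stable zeros,
which would mean stable blow-up. However, the identity \eqref{key} shows that
a zero imposes five real conditions instead of two. These can be avoided
by a small perturbation, and they can be met by a special choice of data.

We fix some notation. Subscripts $t,x,y$ denote derivatives, $z=(x,y)$,
$Q=[-\infty,\infty]^2$, and ${}^*$ is the adjoint. We often use the trace
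inequality $\sup_y\|h(\cdot,y)\|_2\le\|h\|_{H^1}$ and its analogue in $x$.
A map between subsets of (translates of) $H^\infty$ is called
\emph{locally Lipschitz} if, for each point and each $k$, it is Lipschitz from
some $H^j$ norm to the $H^k$ norm on a neighbourhood of that point.

Section 2 attaches a unitary frame to each spin field. Section 3 constructs
the map $W\mapsto S$, and Section 4 inverts it. Theorems \ref{thm;local} and
\ref{thm;generic} are proved in Section 5, Theorem \ref{thm;blow} in Section 6,
and Theorem \ref{thm;long} in Section 7.

\section{Frames parallel along the characteristics}

Identify $V\in\R^3$ with the matrix
\[
\mathbf V=\begin{pmatrix}V_3&V_1+iV_2\\V_1-iV_2&-V_3\end{pmatrix}.
\]
Conjugation by a unitary matrix acts on $\R^3$ as a rotation. Let
$\epsilon_1,\epsilon_2$ be the standard basis of $\C^2$. A \emph{frame} of
$S\in\cX$ is a smooth map $Z:\R^2\to U(2)$, with columns $Z_1,Z_2$ and with all
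derivatives bounded, such that $\mathbf S=Z\mathbf eZ^*$ and
\begin{equation}\label{frame}
Z_2^*\pt_xZ_2=0,\quad \lim_{x\to-\infty}Z_2=\epsilon_2,\qquad
Z_1^*\pt_yZ_1=0,\quad \lim_{y\to-\infty}Z_1=\epsilon_1 .
\end{equation}
The limits are pointwise in the other variable. We write $\zeta=-Z_{12}$ and
\begin{equation}\label{Omega}
\Omega=Z^*Z_x=\begin{pmatrix}\omega_1&u\\-\bar u&0\end{pmatrix},\qquad
\Omega'=Z^*Z_y=\begin{pmatrix}0&v\\-\bar v&\omega_2\end{pmatrix}.
\end{equation}
Each row $(\xi_1,\xi_2)$ of $Z$ then solves the Dirac system
\begin{equation}\label{Dirac}
\pt_x\xi_2=u\xi_1,\qquad \pt_y\xi_1=-\bar v\xi_2 .
\end{equation}

\begin{lem}\label{lem;frame}
Every $S\in\cX$ has exactly one frame. The functions $\zeta,u,v$ belong to
$H^\infty$ and are locally Lipschitz in $S$. They satisfy $|S_x|=2|u|$,
$|S_y|=2|v|$ and
\begin{equation}\label{uv}
4u\bar v=S_x\cdot S_y-i\varphi_{xy},\qquad
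\omega_1=\tfrac i2\varphi_x,\qquad \omega_2=\tfrac i2\varphi_y .
\end{equation}
The pair $(u,v)$ determines $S$. If $Z$ depends differentiably on $t$, the
first equation of \eqref{Ish} is equivalent to
\begin{equation}\label{IshZ}
(Z^*Z_t)_{12}=i(u_x-\omega_1u+v_y+\omega_2v).
\end{equation}
\end{lem}

\begin{prf}{Lemma \ref{lem;frame}}
Let $\Pi=(I-\mathbf S)/2$, a projection of rank one. The column $Z_2$ must be a
unit vector in the range of $\Pi$. For such a vector, $Z_2^*\pt_xZ_2=0$ is
equivalent to
\begin{equation}\label{parallel}
\pt_xZ_2=(\Pi_x\Pi-\Pi\Pi_x)Z_2 .
\end{equation}
This linear equation preserves the length and the range of $\Pi$. So $Z_2$ is
determined up to a phase depending on $y$, which the limit in \eqref{frame}
fixes.

For existence, choose a square outside which $S_3>1/2$. There
$\chi=\Pi\epsilon_2/|\Pi\epsilon_2|$ is a smooth function of $S$. It equals
$\epsilon_2$ at $S=e$, and its second component is real. On a horizontal line
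or half line outside the square, the solutions of \eqref{parallel} in the range
of $\Pi$ are the constant multiples of
\[
\chi\exp\Big(-i\int^x\Im(\bar\chi_1\pt_x\chi_1)\,dx'\Big).
\]
The integrand is quadratic in $\chi_1$. By the Cauchy--Schwarz and trace
inequalities the integral converges at infinity and all its derivatives are
bounded. We start from $x=-\infty$ with this formula, cross the square by
\eqref{parallel}, and then use the formula again. This gives $Z_2$ with bounded
derivatives. The same square serves for all maps near $S$. The same bounds for
differences, with Gronwall's inequality inside the square, show that
$Z_2\in C^k_b$ is locally Lipschitz in $S$. The column $Z_1$ is constructed in
the same way along vertical lines.

For $V\in\R^3$ put $[V]=Z_1^*\mathbf VZ_2$. This vanishes for $V=S$, is an
isometry from $S^\perp$ onto $\C$, and satisfies $[S\times V]=i[V]$.
Differentiating $\mathbf S=Z\mathbf eZ^*$ gives
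\begin{gather*}
[S_x]=-2u,\qquad [S_y]=-2v,\qquad [S_t]=-2(Z^*Z_t)_{12},\\
[S_{xx}]=-2(u_x+\omega_1u),\qquad [S_{yy}]=-2(v_y-\omega_2v).
\end{gather*}
Also $\zeta=\frac12\epsilon_1^*(\mathbf S-\mathbf e)Z_2$. The assertions on
$\zeta,u,v$ and the first identity in \eqref{uv} follow.

The diagonal entries of $\Omega_y-\Omega'_x=\Omega\Omega'-\Omega'\Omega$ give
\[
\pt_y\omega_1=\pt_x\omega_2=-2i\Im(u\bar v)=\tfrac i2\varphi_{xy}.
\]
Since the derivatives of $Z$ are bounded, the limits in \eqref{frame} hold
locally in $C^1$. Thus $\omega_1\to0$ as $y\to-\infty$ and $\omega_2\to0$ as
$x\to-\infty$, which completes \eqref{uv}. In particular $(u,v)$ determines
$\Omega$ and $\Omega'$. These determine $Z$ up to a constant left factor, which
is fixed by \eqref{frame}. Finally \eqref{Ish} reads
\[
(Z^*Z_t)_{12}=i(u_x+\omega_1u+v_y-\omega_2v)+\varphi_xu-\varphi_yv ,
\]
and this is \eqref{IshZ} by \eqref{uv}.
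\end{prf}

\section{Spin fields generated by free waves}

We use the following facts on determinants \cite[Chapters IV, V]{GK1}. The
function $T\mapsto\det(I+T)$ is entire on the trace class and bounded on bounded
sets. It vanishes exactly when $I+T$ is not invertible, and otherwise
\begin{equation}\label{resolvent}
\|(I+T)^{-1}\|\le \frac{\exp\|T\|_{\rm tr}}{|\det(I+T)|}.
\end{equation}

For $F\in L^2(\R^2)$ and $z\in Q$ define a Hilbert--Schmidt operator on
$L^2(\R)$ by
\[
(F^zh)(y')=\mathbf 1_{\{y'<y\}}\int_{-\infty}^xF(x',y')h(x')\,dx' ,
\]
and put
\[
\tau[F,G](z)=\det\big(I+F^z(G^z)^*\big).
\]
The map $\tau:L^2\times L^2\to C(Q)$ is Lipschitz on bounded sets, and
$\tau[F,G]=1$ where $x=-\infty$ or $y=-\infty$. For complex valued
$W\in H^\infty$ let $\tau_W=\tau[W_x,W_y]$. The set
\[
\cD=\{W\in H^\infty\ ;\ \tau_W\ne0\text{ everywhere on }Q\}
\]
is open.

Let $P(y)$ be multiplication by $\mathbf 1_{(-\infty,y)}$, and let $\Gamma(x)$
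be the operator with kernel
\[
\Gamma(x;y',y'')=\int_{-\infty}^xW_x(x',y')\ol{W_y(x',y'')}\,dx' .
\]
Then $\tau_W(z)=\det(I+P(y)\Gamma(x)P(y))$. For $W\in\cD$ the inverses
$R(z)=(I+P(y)\Gamma(x)P(y))^{-1}$ are uniformly bounded by \eqref{resolvent}.
Given $h\in H^1(\R)$ and $z\in\R^2$, the equation
\begin{equation}\label{GLM}
\gamma+\Gamma(x)P(y)\gamma=h
\end{equation}
has the unique solution $\gamma=h-\Gamma(x)P(y)R(z)h\in H^1(\R)$. We write
$E_zh=\gamma(y)$, and define $\wt E_z$ in the same way with $\Gamma(x)^*$ in
place of $\Gamma(x)$. Set
\begin{equation}\label{defs}
\begin{aligned}
\zeta&=E_zW(x,\cdot),&
\kappa&=1-E_z\int_{-\infty}^xW_x(x',\cdot)\ol{W(x',y)}\,dx',\\
u&=-E_zW_x(x,\cdot),\qquad&
v&=-\wt E_zW_y(x,\cdot).
\end{aligned}
\end{equation}
We define $S=\Phi(W)$ and $Z$ by
\begin{equation}\label{Phi}
S_1+iS_2=2\zeta\bar\kappa,\qquad S_3=1-2|\zeta|^2,\qquad
Z=\begin{pmatrix}\bar\kappa\,\bar\tau_W/\tau_W&-\zeta\\
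\bar\zeta\,\bar\tau_W/\tau_W&\kappa\end{pmatrix}.
\end{equation}

\begin{prop}\label{prop;Phi}
The map $\Phi$ sends $\cD$ into $\cX$, and it is smooth from the $H^{k+2}$ norm
to the $H^k$ norm for each $k$. The matrix $Z$ is the frame of $S=\Phi(W)$, the
functions $u,v$ in \eqref{defs} are those of \eqref{Omega}, and
\begin{equation}\label{tau}
\tau_W(z)=\exp\Big(\frac14\int_{-\infty}^x\int_{-\infty}^yS_x\cdot S_y
-\frac i4\varphi(z)\Big),\qquad z\in Q .
\end{equation}
If $e^{it\Delta}W_0\in\cD$ for all $t$ in an interval, then
$\Phi(e^{it\Delta}W_0)$ is a solution on that interval.
\end{prop}

Note that \eqref{tau} implies
\begin{equation}\label{energy}
\|\nabla S\|_2^2\ge-8\log\min_Q|\tau_W| .
\end{equation}

\begin{prf}{Proposition \ref{prop;Phi}}
\emph{Step 1: bounds.}
Substitute $(x',y')=(x+s,y+r)$. The operators $(W_x)^z$ and $(W_y)^z$ become
operators $\mathbf F(z)$ and $\mathbf G(z)$ on the fixed space
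$L^2(-\infty,0)$, with kernels $W_x(x+s,y+r)$ and $W_y(x+s,y+r)$. Their
derivatives in $z$ up to order $k$ are bounded in Hilbert--Schmidt norm by
$C\|W\|_{H^{k+1}}$. Hence $\tau_W$ and $(I+\mathbf F\mathbf G^*)^{-1}$ have
bounded derivatives. In these variables
\[
\zeta(z)=W(z)-\int_{-\infty}^0W_x(x+s,y)
\big[\mathbf G^*(I+\mathbf F\mathbf G^*)^{-1}W(x,y+\cdot)\big](s)\,ds ,
\]
and the other functions in \eqref{defs} have the same form. Put
\[
\lambda_j(x)=\sum_{|\alpha|\le j}\|\pt^\alpha W(x,\cdot)\|_2,\qquad
\mu_j(y)=\sum_{|\alpha|\le j}\|\pt^\alpha W(\cdot,y)\|_2 .
\]
These functions vanish at infinity, and their norms in $L^2\cap L^\infty$ are at
most $C\|W\|_{H^{j+1}}$. The Leibniz rule gives, for $|\alpha|\le k$,
\begin{equation}\label{bounds}
|\pt^\alpha(\zeta-W)|\le C\lambda_k(x)\mu_{k+1}(y),\qquad
|\pt^\alpha(\kappa-1)|\le C\mu_{k+1}(y)^2 .
\end{equation}
Here $C$ depends only on $k$, an upper bound for $\|W\|_{H^{k+1}}$ and a lower
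bound for $|\tau_W|$. So $\zeta\in H^k\cap C_b^k$ and $\kappa\in C_b^k$.

These expressions are composed of bounded real multilinear maps and of
inversion in the Banach algebra $C_b^k(\R^2;\mathcal B(L^2(-\infty,0)))$.
Therefore $\zeta$, $\kappa$ and $S-e\in H^k$ depend smoothly on $W\in H^{k+2}$.
Likewise $u,v,\tau_W$ and $Z$ depend continuously on $W\in\cD$ in every $C_b^k$.

As $x\to-\infty$, the functions to which $E_z$ is applied in the first line of
\eqref{defs} tend to zero in $H^1(\R)$. So $(\zeta,\kappa)\to(0,1)$. As
$y\to-\infty$, we have $(\zeta,\kappa,\tau_W)\to(0,1,1)$ by \eqref{bounds}.
This gives the limits in \eqref{frame}.

The remaining assertions are identities which pass to the limit under this
continuity. It suffices to prove them when $W$ has \emph{finite rank}, that is,
\[
W(x,y)=a(x)^*b(y)\quad\text{with Schwartz functions }a,b:\R\to\C^N .
\]
Such functions are dense in $H^\infty$. For the last assertion we work on a
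compact time interval, where the free waves close to $e^{it\Delta}W_0$ stay in
$\cD$.

\smallskip
\emph{Step 2: finite rank.} Put
\[
A(x)=\int_{-\infty}^xa\,a_x^*,\quad B(y)=\int_{-\infty}^yb\,b_y^*,\quad
\cA=\begin{pmatrix}A&-I\\I&B\end{pmatrix},\quad
\Lambda=\begin{pmatrix}a&0\\0&b\end{pmatrix}.
\]
The matrix $\Lambda$ has $2N$ rows and two columns. Since $A+A^*=aa^*$ and
$B+B^*=bb^*$,
\begin{equation}\label{key}
\cA+\cA^*=\Lambda\Lambda^* .
\end{equation}
The kernel of $\Gamma(x)$ is $b_y(y'')^*A(x)b(y')$. Hence, whether or not
$W\in\cD$,
\begin{equation}\label{taufin}
\tau_W=\det(I+AB)=\det\cA\qquad\text{on }Q .
\end{equation}

Let $W\in\cD$. Solving \eqref{GLM}, we find for $c\in\C^N$
\[
E_z(c^*b)=c^*(I+BA)^{-1}b(y),\qquad
\wt E_z(c^*b_y)=c^*(I+B^*A^*)^{-1}b_y(y).
\]
Write
\[
\Xi=\cA^{-1}\Lambda=(\Xi_1,\Xi_2)=\begin{pmatrix}m_1&m_2\\n_1&n_2\end{pmatrix}.
\]
Then
\[
n_1=-(I+AB)^{-1}a,\quad m_1=-Bn_1,\quad m_2=(I+BA)^{-1}b,\quad n_2=Am_2,
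\]
and \eqref{defs} becomes
\begin{equation}\label{defsfin}
\zeta=a^*m_2,\qquad\kappa=1-b^*n_2,\qquad u=-a_x^*m_2,\qquad v=n_1^*b_y .
\end{equation}
We claim that
\begin{equation}\label{Zfin}
Z=I-\Lambda^*\cA^{-1}\Lambda .
\end{equation}
By \eqref{key} the right side is unitary, and its determinant is
$\det(-\cA^{-1}\cA^*)=\bar\tau_W/\tau_W$. Its second column is
$(-\zeta,\kappa)^T$. A unitary $2\times2$ matrix is determined by its second
column and its determinant, so \eqref{Zfin} holds. In particular
$\mathbf S=I-2Z_2Z_2^*=Z\mathbf eZ^*$ and $|S|=1$.

The identity \eqref{key} also gives $\Lambda^*\cA^{-1}=-Z\Xi^*$. Let $\delta$ be
a derivative, and define $\rho$ by $\delta\cA=\Lambda\,\delta\Lambda^*+\rho$.
Differentiating \eqref{Zfin}, we get
$\delta Z=-Z\,\delta\Lambda^*\,\Xi-\Lambda^*\cA^{-1}(\delta\Lambda-\rho\,\Xi)$,
that is,
\begin{equation}\label{dZ}
Z^*\delta Z=\Xi^*\delta\Lambda-\delta\Lambda^*\,\Xi-\Xi^*\rho\,\Xi .
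\end{equation}
For $\delta=\pt_x$ and $\delta=\pt_y$ we have $\rho=0$. Then \eqref{dZ} is
\eqref{Omega}, with $u,v$ as in \eqref{defsfin} and
\[
\omega_1=\bar p-p,\qquad\omega_2=\bar q-q,\qquad
\text{where }p=a_x^*m_1,\quad q=b_y^*n_2 .
\]
So $Z$ is the frame of $S$. Differentiating $\cA\,\Xi=\Lambda$ gives
\begin{equation}\label{Xi}
\pt_x\Xi_2=u\,\Xi_1,\qquad\pt_y\Xi_1=-\bar v\,\Xi_2 .
\end{equation}
Let $\log\tau_W$ be the continuous logarithm on $Q$ which vanishes where
$x=-\infty$ or $y=-\infty$. Then
$\pt_x\log\tau_W=\operatorname{tr}(\cA^{-1}\cA_x)=p$, and $p_y=u\bar v$ by
\eqref{Xi}. With \eqref{uv} this proves \eqref{tau}.

\smallskip
\emph{Step 3: time evolution.}
Let $a_t=-ia_{xx}$ and $b_t=ib_{yy}$, so that $W_t=i\Delta W$. Integration by
parts gives
\begin{equation}\label{At}
A_t=aa_t^*-ia_xa_x^*,\qquad B_t=bb_t^*+ib_yb_y^* .
\end{equation}
Thus $\rho=\operatorname{diag}(-ia_xa_x^*,\,ib_yb_y^*)$ for $\delta=\pt_t$, and
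\eqref{dZ} yields
\[
(Z^*Z_t)_{12}=in_1^*b_{yy}-ia_{xx}^*m_2-i\bar pu-iqv .
\]
By \eqref{defsfin} and \eqref{Xi},
\[
-a_{xx}^*m_2=u_x+pu,\qquad n_1^*b_{yy}=v_y+\bar qv .
\]
Substituting these, we obtain \eqref{IshZ}.
\end{prf}

\section{Triangular factorization for the Dirac system}

We now show that every spin field, of any size and degree, is of the form
$\Phi(W)$.

\begin{prop}\label{prop;Psi}
The map $\Phi:\cD\to\cX$ is bijective, and its inverse $\Psi$ is locally
Lipschitz. In particular $\Phi$ is a homeomorphism.
\end{prop}

\begin{prf}{Proposition \ref{prop;Psi}}
\emph{Step 1: definition of $\Psi$.}
Let $S\in\cX$, and take $Z,\zeta,u,v$ from Lemma \ref{lem;frame}. Define
\begin{align*}
(K(x)h)(y)&=u(x,y)\int_{-\infty}^y\ol{v(x,y')}h(y')\,dy',\\
(\wt K(x)h)(y)&=v(x,y)\int_{-\infty}^y\ol{u(x,y')}h(y')\,dy' .
\end{align*}
The norms on $H^j(\R)$ of these operators and of their $x$ derivatives are
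bounded by finite sums of terms
$C\|\pt^\alpha u(x,\cdot)\|_2\|\pt^{\alpha'}v(x,\cdot)\|_2$. Such terms are
bounded and integrable in $x$. So the linear equations
\[
U_x=UK,\qquad \wt U_x=\wt U\wt K,\qquad U(-\infty)=\wt U(-\infty)=I
\]
have unique solutions, given by norm convergent iteration series. These
solutions, their inverses and their $x$ derivatives are uniformly bounded on
each $H^j(\R)$. Moreover $U^{\pm1}$ and $\wt U^{\pm1}$ have limits at
$x=+\infty$. No smallness is needed here. Define $W=\Psi(S)$ by
\[
W(x,\cdot)=U(x)\zeta(x,\cdot).
\]
Then $W\in H^\infty$. By Gronwall's inequality and Lemma \ref{lem;frame}, $\Psi$
is locally Lipschitz.

\smallskip
\emph{Step 2: the derivatives of $W$.} We prove
\begin{equation}\label{WxWy}
W_x(x,\cdot)=-U(x)u(x,\cdot),\qquad W_y(x,\cdot)=-\wt U(x)v(x,\cdot).
\end{equation}
The first row of $Z$ solves \eqref{Dirac}. Hence
\begin{equation}\label{Z11}
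Z_{11}=1+\int_{-\infty}^y\bar v\zeta\,dy',\qquad
\zeta_x=-uZ_{11}=-u-K\zeta .
\end{equation}
This gives the first identity.

For the second, fix $x_0$ and put $h=W(x_0,\cdot)$. Let
\[
\xi_2(x,\cdot)=U(x)^{-1}h,\qquad \xi_1=-\int_{-\infty}^y\bar v\xi_2\,dy' .
\]
The row $\xi=(\xi_1,\xi_2)$ solves \eqref{Dirac}. Therefore
$\xi_x-\xi\Omega=(\eta_1,0)$ and $\xi_y-\xi\Omega'=(0,\eta_2)$, where
\[
\eta_1=\pt_x\xi_1-\omega_1\xi_1+\bar u\xi_2,\qquad
\eta_2=\pt_y\xi_2-v\xi_1-\omega_2\xi_2 .
\]
The equality of the mixed derivatives of $\xi Z^{-1}$ reads
\[
\pt_y\eta_1=\bar u\eta_2,\qquad\pt_x\eta_2=-v\eta_1 .
\]
Since $\eta_1\to0$ as $y\to-\infty$, we obtain $\pt_x\eta_2=-\wt K\eta_2$. As
$x\to-\infty$, we have $\xi_2\to h$ in $H^1(\R)$ and $v(x,\cdot)\to0$ in $L^2$,
while $\omega_2\to0$ pointwise and boundedly. So $\eta_2\to h'$ in $L^2$. It
follows that $\wt U(x)\eta_2(x,\cdot)=h'$ for every $x$.

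On the line $x=x_0$ we have $\xi_2=\zeta$, and so $\xi=(1,0)-(Z_{11},Z_{12})$ by
\eqref{Z11}. There $\xi_y-\xi\Omega'=-(1,0)\Omega'=(0,-v)$. This proves the
second identity at $x_0$.

\smallskip
\emph{Step 3: $W\in\cD$ and $\Phi(W)=S$.}
The operator $K+\wt K^*$ has rank one, with kernel $u(x,y)\ol{v(x,y')}$. By
\eqref{WxWy},
\[
\pt_x(U\wt U^*)=U(K+\wt K^*)\wt U^*=\pt_x\Gamma .
\]
Consequently
\begin{equation}\label{factor}
I+\Gamma(x)=U(x)\wt U(x)^*,\qquad -\infty\le x\le\infty .
\end{equation}

Fix $z\in Q$ and write $P=P(y)$. The operators $T$ with $PT=PTP$ form a closed
algebra. It contains all $K(x')$ and $\wt K(x')$, hence also $U^{\pm1}$ and
$\wt U^{\pm1}$. Thus $PUP$ and $P\wt UP$ are invertible on the range of $P$. By
\eqref{factor}, so is $P(I+\Gamma)P=(PUP)(P\wt UP)^*$. This shows that
$W\in\cD$.

Now let $z$ be finite, and let $\gamma$ solve \eqref{GLM}. Then
$h=(I-P)\gamma+U\wt U^*P\gamma$, and applying $PU^{-1}$ gives
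\[
PU^{-1}h=P\gamma+P(\wt U^*-I)P\gamma .
\]
We have $\wt U(x)^*-I=\int_{-\infty}^x\wt K(x')^*\wt U(x')^*dx'$. The functions
$\wt U(x')^*P\gamma$ are bounded in $L^2$ and vanish on $(y,\infty)$. So for
$y'<y$,
\[
|(U^{-1}h)(y')-\gamma(y')|
\le C\|u(\cdot,y')\|_2\,\|v\|_{L^2(\R\times(y',y))}.
\]
Letting $y'\uparrow y$, we get $E_zh=(U(x)^{-1}h)(y)$. The adjoint of
\eqref{factor} gives $\wt E_zh=(\wt U(x)^{-1}h)(y)$ in the same way. By
\eqref{defs} and \eqref{WxWy}, the maps $\Phi(W)$ and $S$ have the same pair
$(u,v)$. They are equal by Lemma \ref{lem;frame}.

\smallskip
\emph{Step 4: $\Psi(\Phi(W))=W$ for $W\in\cD$.}
By continuity we may assume that $W$ has finite rank. Fix $x_0$ and put
$\xi_j=a(x_0)^*m_j$. By \eqref{Xi} this pair solves \eqref{Dirac}. Also
$\xi_1\to0$ as $y\to-\infty$, and $\xi_2(x,\cdot)\to W(x_0,\cdot)$ in $L^2$ as
$x\to-\infty$. Hence $\pt_x\xi_2=-K\xi_2$, and
$U(x)\xi_2(x,\cdot)=W(x_0,\cdot)$ for all $x$. Since $\xi_2=\zeta$ at $x=x_0$,
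the claim follows.
\end{prf}

\section{Well-posedness for large data}

\subsection{Local existence, uniqueness and continuation}
We first show that every solution comes from a free wave.

\begin{prf}{Theorem \ref{thm;local}}
Let $W(t)=e^{it\Delta}\Psi(S_0)$, and let $(T_-,T_+)$ be the component of the
open set $\{t\,;\,W(t)\in\cD\}$ which contains $0$. By Propositions
\ref{prop;Phi} and \ref{prop;Psi}, $\Phi(W(t))$ is a solution on this interval
with datum $S_0$. It has the stated continuity property, because $\cD$ is open
and $\Phi,\Psi$ are continuous.

Conversely, let $S$ be any solution on an interval $I\ni0$ with datum $S_0$, and
let $t_0\in I$. Near $t_0$ the curve
\[
\wt S(t)=\Phi\big(e^{i(t-t_0)\Delta}\Psi(S(t_0))\big)
\]
is also a solution. It agrees with $S$ at $t_0$, so by \eqref{Ish} the time
derivatives agree there too. Thus $\|S(t)-\wt S(t)\|_{H^j}=o(|t-t_0|)$ for
every $j$. Since $\Psi$ is locally Lipschitz,
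\[
\|\Psi(S(t))-e^{i(t-t_0)\Delta}\Psi(S(t_0))\|_2=o(|t-t_0|).
\]
So $e^{-it\Delta}\Psi(S(t))$ has zero derivative in $L^2$ at every point of $I$.
It follows that $W(t)=\Psi(S(t))\in\cD$ on $I$. This proves uniqueness and the
maximality of $(T_-,T_+)$.

If $T_+<\infty$, then $\tau_{W(T_+)}$ vanishes at some point of $Q$. As $W(t)$
is Lipschitz in $H^1$, we have $\min_Q|\tau_{W(t)}|\le C(T_+-t)$. The lower
bound now follows from \eqref{energy}.
\end{prf}

\subsection{Global existence for generic data}
We begin by counting the conditions imposed by a zero of the determinant. Let
$W=a^*b$ have finite rank. Denote by $J=(A-A^*)/2$ and $J'=(B-B^*)/2$ the
skew-Hermitian parts of $A$ and $B$. They belong to the real vector space
$\mathfrak u(N)$. We set $a(\infty)=b(\infty)=0$.

\begin{lem}\label{lem;codim}
If $\tau_W(z)=0$ for some $z\in Q$, there are nonzero $m,n\in\C^N$ such that,
at $z$,
\begin{equation}\label{five}
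Jm=n,\qquad J'n=-m,\qquad a^*m=0,\qquad b^*n=0 .
\end{equation}
The set of all $(J,J',a,b)\in\mathfrak u(N)^2\times\C^{2N}$ for which such $m,n$
exist is a smooth image of a manifold whose dimension is $5$ less than that of
the ambient space. If $a$ or $b$ is omitted together with its equation, the
same holds with $3$ in place of $5$.
\end{lem}

\begin{prf}{Lemma \ref{lem;codim}}
By \eqref{taufin}, $\cA$ annihilates a nonzero vector $w=(m,n)$. This means
$Am=n$ and $Bn=-m$, so neither $m$ nor $n$ vanishes. By \eqref{key},
\[
0=2\Re(w^*\cA w)=|a^*m|^2+|b^*n|^2 .
\]
Since $A=J+\frac12aa^*$ and $B=J'+\frac12bb^*$, we obtain \eqref{five}.

For $m\ne0$, the map $J\mapsto Jm$ sends $\mathfrak u(N)$ onto the real
hyperplane $\{n\,;\,\Re m^*n=0\}$. The pairs of nonzero vectors with
$\Re m^*n=0$, taken modulo a common nonzero complex factor, form a manifold of
real dimension $4N-3$. Over each such pair, \eqref{five} defines an affine
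subspace of real codimension
\[
(2N-1)+(2N-1)+2+2=4N+2 .
\]
The set in question is the projection of this affine bundle, and
$(4N+2)-(4N-3)=5$. Omitting one of the last two equations lowers the count by
$2$.
\end{prf}

\begin{prf}{Theorem \ref{thm;generic}}
We study the zeros of $\tau_{e^{it\Delta}W_0}(z)$ for $W_0\in H^\infty$. There
are none with $x=-\infty$ or $y=-\infty$.

At the corner $z=(\infty,\infty)$ the determinant does not depend on $t$. This
follows from \eqref{taufin} and \eqref{At} for finite rank, and by density in
general. For $W_0$ of finite rank, $\tau_{sW_0}(\infty,\infty)$ is a polynomial
in $s\in\R$ which equals $1$ at $s=0$. Hence the set of $W_0$ with
$\tau_{W_0}(\infty,\infty)\ne0$ is open and dense in $H^\infty$.

The remaining points $(t,z)$ form three manifolds: the interior, where $x,y$
are finite, and the two faces where exactly one of them is $+\infty$. Let $M$ be
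one of these, and let $\mathcal K\subset M$ be compact. The set
\[
O_{\mathcal K}=\{W_0\in H^\infty\ ;\ \tau_{e^{it\Delta}W_0}(z)\ne0
\text{ for all }(t,z)\in\mathcal K\}
\]
is open. We show that it is dense.

It suffices to approximate a nonzero finite combination $W_0$ of products of
Hermite functions. Write $W_0=a^*b$ with $N$ minimal. Then the components of $a$
are linearly independent finite combinations of Hermite functions, and so are
those of $b$. Let $a_t=-ia_{xx}$ and $b_t=ib_{yy}$. At each time the components
of $a$ are real analytic, linearly independent and decaying. Hence the
components of $a_x$ are linearly independent on every interval. The same is true
of $b_y$.

Fix $(t,z)\in\mathcal K$. Consider the map which sends the initial values of
$(a,b)$ to
\begin{equation}\label{eval}
\big(J(t,x),\,J'(t,y),\,a(t,x),\,b(t,y)\big),
\end{equation}
where $a$ is omitted if $x=\infty$ and $b$ is omitted if $y=\infty$. Its
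differential is onto. Indeed, the free group is a bijection of the Schwartz
class, so we may choose the variation $\alpha$ of $a$ at time $t$. For
$\alpha\in C_c^\infty((-\infty,x);\C^N)$ the variation of $J(t,x)$ is
$D-D^*$, where $D=\int\alpha\,a_x^*$. By linear independence, $D$ can be any
matrix. These variations leave $a(t,x)$ unchanged, and for finite $x$ other
variations change $a(t,x)$ arbitrarily. The same argument applies to $J'$ and
$b$.

By the compactness of $\mathcal K$ we can choose finitely many Schwartz
variations, with real coefficients $\theta\in\R^L$, so that \eqref{eval} is a
submersion in $(\theta,t,z)$ on a neighbourhood of $\{0\}\times\mathcal K$ in
$\R^L\times M$. Form the fibre product of this submersion with the manifold of
Lemma \ref{lem;codim}. It is a manifold of dimension $L+3-5$ in the interior
case, and $L+2-3$ on a face. Both numbers are less than $L$, so its projection
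to $\R^L$ has measure zero. By Lemma \ref{lem;codim}, every small $\theta$
outside this projection gives an element of $O_{\mathcal K}$. Thus
$O_{\mathcal K}$ is dense.

Exhaust the three manifolds by countably many compact sets. By Baire's theorem,
\[
\{W_0\in H^\infty\ ;\ e^{it\Delta}W_0\in\cD\text{ for all }t\in\R\}
\]
is a dense $G_\delta$ subset of $H^\infty$, and it is contained in $\cD$. Its
image under the homeomorphism $\Phi$ is exactly the set of data with global
solutions. The set of data whose solution exists on $[-T,T]$ contains this
image, and it is open by Theorem \ref{thm;local}.
\end{prf}

\section{Blow-up in finite time}

Let $W=f(t,x)g(t,y)$, where $f$ and $g$ are Schwartz solutions of
$f_t=if_{xx}$ and $g_t=ig_{yy}$. With $N=1$, $a=\bar f$ and $b=g$, the formulas
of Section 3 become
\begin{equation}\label{rank1}
\begin{gathered}
A=\int_{-\infty}^x\bar ff_x,\qquad B=\int_{-\infty}^yg\bar g_y,\qquad
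\tau_W=1+AB,\\
\zeta=\frac{fg}{\tau_W},\qquad\kappa=\frac{1-A\bar B}{\tau_W},\qquad
u=-\frac{f_xg}{\tau_W}.
\end{gathered}
\end{equation}
If $W(t)\in\cD$, then $\zeta(t)$ and $S(t)-e$ are Schwartz functions. By Lemma
\ref{lem;codim}, $\tau_W$ can vanish only at points of $Q$ where $f=g=0$. We
choose $f$ and $g$ with one finite zero each.

\begin{prf}{Theorem \ref{thm;blow}}
We place the singularity at $t=0$ and translate time at the end. Let
\[
h(t,s)=\frac{s}{(1+2it)^{3/2}}\exp\Big(-\frac{s^2}{2(1+2it)}\Big),\qquad
\sigma=\sqrt{1+4t^2}.
\]
Then $h_t=ih_{ss}$, and
\begin{gather*}
|h|^2=\sigma^{-3}s^2e^{-s^2/\sigma^2},\qquad
\Im(\bar hh_s)=\frac{2ts}{\sigma^2}|h|^2,\\
\int_{-\infty}^0|h|^2ds=\frac{\sqrt\pi}4,\qquad
\int_{-\infty}^0s|h|^2ds=-\frac\sigma2 .
\end{gather*}
Put $\nu=4/\sqrt\pi$, $\xi=x-2\nu t$, $\eta=y+2\nu t$, and take the Galilean
transforms
\[
f=e^{i(\nu x-\nu^2t)}h(t,\xi),\qquad g=e^{i(-\nu y-\nu^2t)}h(t,\eta).
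\]
We obtain
\begin{align*}
A&=\tfrac12|h(t,\xi)|^2
 +i\int_{-\infty}^\xi\Big(\nu+\frac{2ts}{\sigma^2}\Big)|h|^2ds,\\
B&=\tfrac12|h(t,\eta)|^2
 +i\int_{-\infty}^\eta\Big(\nu-\frac{2ts}{\sigma^2}\Big)|h|^2ds .
\end{align*}

A zero of $\tau_W$ requires $\xi,\eta\in\{0,\infty\}$. We have
$A=i(1-t/\sigma)$ at $\xi=0$ and $B=i(1+t/\sigma)$ at $\eta=0$, and both equal
$2i$ at infinity. The four values of $\tau_W$ are therefore
\[
\frac{t^2}{\sigma^2},\qquad-1+\frac{2t}\sigma,\qquad-1-\frac{2t}\sigma,
\qquad-3 .
\]
Since $2|t|<\sigma$, the only zero in $\R\times Q$ is $(t,x,y)=(0,0,0)$. Hence
$S=\Phi(W)$ is a maximal solution on $(-\infty,0)$. By \eqref{rank1} it extends
smoothly to $t=0$ away from the origin.

At $t=0$ and $(x,y)=r(\cos\vartheta,\sin\vartheta)$,
\[
A=i+\tfrac12x^2+O(r^3),\quad B=i+\tfrac12y^2+O(r^3),\quad fg=xy+O(r^3).
\]
So $\tau_W=\frac i2r^2+O(r^3)$ and $1-A\bar B=\frac i2(x^2-y^2)+O(r^3)$. As
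$r\to0$ we get $\zeta\to-i\sin2\vartheta$ and $\kappa\to\cos2\vartheta$. By
\eqref{Phi} this is the stated profile.

For $t<0$ we have $S=e$ at $\xi=\eta=0$. At $\xi=\eta=|t|$,
\[
A=i(1-t)+\tfrac12t^2+O(|t|^3),\qquad B=i(1+t)+\tfrac12t^2+O(|t|^3).
\]
There $\tau_W=(1+i)t^2+O(|t|^3)$ and $|fg|=t^2+O(t^4)$. Thus $|\zeta|^2\to1/2$
and $S_3\to0$ as $t\uparrow0$. The two points are at distance $\sqrt2|t|$, so
$\|\nabla S(t)\|_\infty\ge c/|t|$ for small $|t|$. The required datum is
$S(-1)$.
\end{prf}

\section{Behaviour for large time}

The alternative in Theorem \ref{thm;long} is decided by the limit of the
determinant in the variable $z/2t$.

\begin{prf}{Theorem \ref{thm;long}}
\emph{Step 1: the limiting determinant.}
Let $W_0=\Psi(S_0)$ and $W(t)=e^{it\Delta}W_0$. Define unitary operators on
$L^2(\R^2)$ by
\[
(M_th)(z)=\frac1{2it}e^{i|z|^2/4t}h\Big(\frac z{2t}\Big),\qquad t>0 .
\]
If $\hat h$ is the unitary Fourier transform of $h\in L^2$, then
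$e^{it\Delta}h-M_t\hat h\to0$ in $L^2$ as $t\to\infty$. The operator $M_t$ is a
tensor product of one dimensional unitary operators, each a dilation followed by
multiplication by a phase. Hence $(M_tF)^{2tz}((M_tG)^{2tz})^*$ is unitarily
equivalent to $F^z(G^z)^*$, and
\[
\tau[M_tF,M_tG](2tz)=\tau[F,G](z).
\]
Put $F^+=\widehat{\pt_xW_0}$, $G^+=\widehat{\pt_yW_0}$ and
$\tau^+=\tau[F^+,G^+]$. It follows that
\begin{equation}\label{taulim}
\tau_{W(t)}(2tz)\to\tau^+(z)\quad\text{uniformly on }Q .
\end{equation}

The function $\tau^+$ is real. Indeed, if $\hat W_0=a^*b$ has finite rank, then
\[
\tau^+=\det(I+A^+B^+),\qquad
A^+=\int_{-\infty}^xs\,aa^*ds,\quad B^+=\int_{-\infty}^ys\,bb^*ds .
\]
The matrices $A^+,B^+$ are Hermitian, so
$\ol{\tau^+}=\det(I+B^+A^+)=\tau^+$. The general case follows by density.

If $\tau^+$ has a zero in $Q$, then (b) follows from \eqref{taulim} and
\eqref{energy}. Otherwise $\tau^+>0$ on $Q$, because $Q$ is connected and
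$\tau^+=1$ at $x=-\infty$. We assume this in the next two steps.

\smallskip
\emph{Step 2: the degree vanishes.}
For large $t$ we have $\Re\tau_{W(t)}>0$ on $Q$. By \eqref{tau} and continuity,
$|\varphi|<2\pi$ on $Q$. Since $\varphi(\infty,\infty)=4\pi\deg S(t)$, the
degree of $S(t)$ is zero, and so is that of $S_0$. Thus a nonzero degree forces
$\tau^+$ to vanish somewhere, and hence forces (b).

\smallskip
\emph{Step 3: scattering.}
By \eqref{taulim} and $T_+=\infty$, $|\tau_{W(t)}|$ is bounded below on
$[0,\infty)\times Q$. So \eqref{bounds} holds uniformly in $t\ge0$, and $S(t)-e$
is bounded in every $H^k$.

For a Schwartz function $h$, the one dimensional dispersive estimate gives
\[
\sup_y\|(e^{it\Delta}h)(\cdot,y)\|_2\le Ct^{-1/2}\int\|h(\cdot,y)\|_2\,dy .
\]
By density and the trace inequality, $\sup_y\mu_1(t,y)\to0$. Hence $\kappa\to1$
uniformly by \eqref{bounds}. As $|\zeta|^2+|\kappa|^2=1$, also $\zeta\to0$
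uniformly. Thus $S\to e$ uniformly, and
\begin{equation}\label{reduce}
\|S_1+iS_2-2\zeta\|_2+\|S_3-1\|_2\to0 .
\end{equation}

For $h,F,G\in L^2(\R^2)$ such that $\tau[F,G]$ has no zero, define
\begin{multline*}
\cN(h,F,G)(z)=h(z)\\
-\int_{-\infty}^xF(x',y)
\Big[(G^z)^*\big(I+F^z(G^z)^*\big)^{-1}h(x,\cdot)\Big](x')\,dx' .
\end{multline*}
Then $\zeta=\cN(W,W_x,W_y)$. The integral is at most
$C\|h(x,\cdot)\|_2\|F(\cdot,y)\|_2$, whose norm in $L^2(\R^2)$ is
$C\|h\|_2\|F\|_2$. The operator acting on $h(x,\cdot)$ depends continuously on
$(F,G)$, uniformly in $z$. So $\cN$ is continuous with values in $L^2$. The
change of variables in Step 1 gives $\cN(M_th,M_tF,M_tG)=M_t\cN(h,F,G)$.
Therefore
\[
M_t^{-1}\zeta(t)\to\cN(\hat W_0,F^+,G^+)\quad\text{in }L^2 .
\]
Define $\psi_+$ by $\hat\psi_+=2\cN(\hat W_0,F^+,G^+)$. With \eqref{reduce} we
get $e^{-it\Delta}(S_1+iS_2)\to\psi_+$ in $L^2$. The uniform $H^k$ bounds and
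interpolation give $\psi_+\in H^\infty$ and the convergence in (a). Since the
energy is bounded in case (a), the two cases exclude each other.

\smallskip
\emph{Step 4: an example of linear growth.}
In \eqref{rank1} take $f(0,x)=e^{ix-x^2/2}$ and $g(0,y)=e^{-iy-y^2/2}$. With
$\sigma=\sqrt{1+4t^2}$, $x=2t+\sigma\xi$ and $y=-2t+\sigma\eta$, we have
$|f|^2=\sigma^{-1}e^{-\xi^2}$, $|g|^2=\sigma^{-1}e^{-\eta^2}$ and
\begin{align*}
A&=\tfrac12|f|^2+i\int_{-\infty}^\xi\Big(1+\frac{2ts}\sigma\Big)e^{-s^2}ds,\\
B&=\tfrac12|g|^2+i\int_{-\infty}^\eta\Big(1-\frac{2ts}\sigma\Big)e^{-s^2}ds .
\end{align*}
Neither $f$ nor $g$ has a finite zero, and $\tau_W(\infty,\infty)=1-\pi\ne0$. So
the solution is global. As $t\to\infty$,
\[
\tau_W=1-I_+(\xi)I_-(\eta)+O(1/t),\qquad
I_\pm(r)=\int_{-\infty}^r(1\pm s)e^{-s^2}ds .
\]
For $0\le\eta\le1$ we have $I_-(\eta)\ge I_-(0)=(1+\sqrt\pi)/2>1$. On
$[-1,\infty)$ the function $I_+$ increases from a negative value to $\sqrt\pi$.
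Hence there is a continuous function $\xi_*:[0,1]\to(-1,\infty)$ with
$I_+(\xi_*(\eta))I_-(\eta)=1$.

Consider the set where $0\le\eta\le1$ and $|\xi-\xi_*(\eta)|\le1/t$. For large
$t$, on this set
\[
|\tau_W|\le\frac Ct,\qquad
|f_xg|\ge\Big|1+\frac{2t\xi}\sigma\Big|\,|fg|\ge\frac ct .
\]
So $|S_x|=2|u|\ge c'>0$ there. The area of the set in the $(x,y)$ plane is
$2\sigma^2/t\ge8t$, which gives $\|\nabla S(t)\|_2^2\ge c''t$.
\end{prf}

\noindent{\bf Remark.}
In the last example the gradient stays of order one along a curve whose length
is proportional to $t$. All our proofs use the integrable coupling $\beta=1$
and the radiation condition in \eqref{Ish}. They say nothing about large
solutions of \eqref{Ish2} for other values of $\beta$.

\end{document}
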